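\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\f}{\mathbf}
\newcommand{\ul}{\underline}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hG}{\widehat G}
\newcommand{\hs}[1]{\lVert #1\rVert_{\mathrm{HS}}}
\DeclareMathOperator{\tr}{Tr}
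\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\title{The localization length and universal conductance fluctuations\\ of the block Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional block Anderson model, a random band matrix whose diagonal blocks are independent $W\times W$ Wigner matrices. For any fixed disorder strength and bulk energy, we find the asymptotics of its smallest Lyapunov exponents as $W\to\infty$. In particular, the localization length is $(c+o(1))\beta W^2$, where $c$ is explicit and $\beta=1,2$ is the symmetry index. We also derive the DMPK equation for the transmission eigenvalues, and prove that in the diffusive regime the conductance is asymptotically Gaussian with variance $2/(15\beta)$. The matrix entries may be discrete. The proof rests on an isotropic self-consistent equation whose error is uniform in the expectation of the matrix.
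\end{abstract}

\section{Introduction}

\subsection{Overview}
A disordered wire with $W$ channels is modelled by a random band matrix of band width $W$. A standard example is the block Anderson model \cite{Weg,PSSS}, which acts on sequences $\psi_x\in\C^W$, $x\in\mathbb Z$, by
\begin{equation}\label{model}
(\mathcal H\psi)_x:=\psi_{x+1}+\psi_{x-1}+\lambda V_x\psi_x\,.
\end{equation}
Here the $V_x$ are independent Wigner matrices, either real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). The physical theory of thick wires, reviewed in \cite{Bee}, makes three precise predictions.
\begin{enumerate}
\item The $k$-th smallest positive Lyapunov exponent is proportional to $(k-1+1/\beta)/W$. Hence the localization length, measured in matrix indices, is asymptotic to $c\beta W^2$, and it doubles when time reversal symmetry is broken \cite{Dor,EL,FM}.
\item The transmission eigenvalues of a wire of $L$ blocks evolve in $L$ according to the Dorokhov--Mello--Pereyra--Kumar (DMPK) equation \cite{Dor,MPK}.
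\item For $1\ll L\ll W$ the conductance differs from the value given by Ohm's law by a random variable with mean $(\beta-2)/(3\beta)$ and variance $2/(15\beta)$, whatever the length, width and disorder. These effects are called \emph{weak localization} and \emph{universal conductance fluctuations} \cite{Alt,LS,MS}.
\end{enumerate}

Mathematical work on band matrices has determined the order of the localization length. After the polynomial upper bounds of \cite{Sch,PSSS,CS,CPSS}, Drogin \cite{Dro1} proved the bound $CW^2$; see also \cite{FZ} for the resulting Poisson statistics. Lower bounds $W^{2-\varepsilon}$ were proved in \cite{YY,ER}, and in \cite{TYY} for block Schr\"odinger operators. The result closest to (i) is that of Drogin \cite{Dro2}, who showed that for GOE blocks the Lyapunov exponents of \eqref{model} are separated by at least $c/W$. These works do not identify the constants in (i), and the upper bounds on the localization length require entries with a density.

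Sharp results are available in a different limit, in which $\lambda\to0$ at fixed $W$ and the phases of the wave function average out between scattering events. See \cite{SS,RS} for the Lyapunov exponents, and \cite{BD,BBD,VV} for the DMPK equation and its relatives. The solution of the DMPK equation itself has been analysed further in \cite{WW}. As far as we know, none of (i)--(iii) has been proved for a Hamiltonian such as \eqref{model} at fixed disorder.

In this paper we prove (i), (ii) and (iii) for \eqref{model}, for every fixed $\lambda>0$ and every energy in the bulk (Theorems \ref{thm:lyap}, \ref{thm:dmpk} and \ref{thm:ucf}). The constants are explicit, and the entries are subject to no regularity assumption. Our argument uses the deterministic hopping in \eqref{model}, and we do not treat band matrices with random off-diagonal blocks.

We now describe the proof. Its starting point is the method of He, Knowles and Rosenthal \cite{HKR} for mean-field matrices $A+H$. By a cumulant expansion of high moments, they derive the self-consistent equation for the Green function directly in isotropic form, with an error that does not depend on the expectation $A$. We apply this idea to a single block, and take for $A$ the effective Hamiltonian of the entire wire to its left. This matrix is non-Hermitian and unbounded, and it encodes a sample that may be far longer than the localization length. The insensitivity to $A$ is what allows us to proceed without any information on it. Three further ingredients are needed.
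\begin{enumerate}
\item[(a)] We terminate the wire by an absorbing boundary, which keeps the Green function of the last block bounded in norm at real energy. A new block is added by switching its potential on while switching its absorption off. This is the characteristic flow of \cite{SW,YY}, run on one block at a time.
\item[(b)] The reflection matrix at the opposite end of the wire is holomorphic in the potential. The mixed holomorphic--antiholomorphic part of its generator turns out to be \emph{exactly} the DMPK operator. The other parts involve overlaps between incoming and outgoing open channels, and the isotropic equation shows that each block contracts these overlaps. This replaces the random phase hypothesis of the physical theory.
\item[(c)] The deterministic equation along the wire is globally stable. The wire therefore recovers from any rare event within $(\log W)^2$ blocks, and we can let $L\to\infty$ at fixed $W$.
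\end{enumerate}

\subsubsection*{Conventions}
The large parameter is $W$. Quantities called \emph{fixed} or \emph{constant} do not depend on $W$, and implicit constants may depend on all of them. For a $W\times W$ matrix $B$ we write $\ul B:=W^{-1}\tr B$ and $\im B:=(B-B^*)/2\ii$, and denote by $\|B\|$ and $\hs B$ its operator and Hilbert--Schmidt norms. Scalars are identified with multiples of the identity, and $\C_+$ is the open upper half-plane.

\subsection{Basic definitions}
The following two assumptions are in force throughout.

\begin{assumption}
The $V_x$ are independent copies of a Hermitian $W\times W$ matrix $V$ with independent upper-triangular entries. The variable $\sqrt WV_{ab}$ has the law of $\xi$ for $a<b$ and that of $\xi_d$ for $a=b$. Here $\xi$ and $\xi_d$ are fixed and centred, all their moments are finite, and $\E|\xi|^2=1$. Either $\xi$ is real ($\beta=1$), or $\E\xi^2=0$ and $\bar\xi$ has the law of $\xi$ ($\beta=2$).
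\end{assumption}

\begin{assumption}
The numbers $\lambda>0$ and $E\in\R$ are fixed, and there is an $m\in\C_+$ such that
\begin{equation*}
m=\frac1\pi\int_0^\pi\frac{\dd k}{2\cos k-E-\lambda^2m}\,.
\end{equation*}
\end{assumption}

The solution $m$ is then unique. It exists exactly when $E$ is in the bulk, that is, when the free convolution of the arcsine law and the semicircle law of variance $\lambda^2$ has positive density at $E$ \cite{Bia}. Evaluating the integral gives a $\mu\in\C_+$ with $|\mu|<1$ and
\begin{equation}\label{mu}
\mu+\mu^{-1}=-E-\lambda^2m\,,\qquad m=\mu+\mu^2m\,.
\end{equation}
The inverse mean free path is
\begin{equation*}
\kappa:=\frac{\lambda^2}{4\sin^2\varphi}\,,\qquad \varphi:=\arg\mu\,.
\end{equation*}

\begin{definition}[Stochastic domination]
An event holds \emph{with high probability} if its probability is $1-O(W^{-D})$ for every fixed $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le W^\varepsilon Y$ with high probability for every fixed $\varepsilon>0$. For a matrix $B$, the notation $B=O_\prec(Y)$ means that $\langle\f v,B\f w\rangle\prec Y$ for all deterministic unit vectors $\f v,\f w$. These bounds are uniform in all parameters that are not fixed.
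\end{definition}

\subsection{The Lyapunov exponents}
The equation $\mathcal H\psi=E\psi$ is solved by the transfer matrices
\begin{equation*}
\begin{pmatrix}\psi_{x+1}\\ \psi_x\end{pmatrix}=\mathcal M_x\begin{pmatrix}\psi_x\\ \psi_{x-1}\end{pmatrix},\qquad
\mathcal M_x:=\begin{pmatrix}E-\lambda V_x&-1\\1&0\end{pmatrix}.
\end{equation*}
As $L\to\infty$, the logarithms of the singular values of $\mathcal M_L\cdots\mathcal M_1$, divided by $L$, converge almost surely to deterministic numbers $\pm\gamma_k$ with $0\le\gamma_1\le\dots\le\gamma_W$; see \cite{BL}.

\begin{theorem}[Lyapunov exponents]\label{thm:lyap}
For every fixed $k\ge1$ we have
\begin{equation*}
\gamma_k=\frac\kappa W\Big(k-1+\frac1\beta\Big)+O_\prec(W^{-3/2})\,.
\end{equation*}
\end{theorem}

\begin{remark}
The localization length of the band matrix \eqref{model} is therefore
\begin{equation*}
\frac W{\gamma_1}=\frac{4\beta\sin^2\varphi}{\lambda^2}\,W^2\big(1+O_\prec(W^{-1/2})\big)\,.
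\end{equation*}
The energy $E=0$ is in the bulk for all $\lambda$, and there $\sin\varphi=1$. As $\lambda\to0$ with $|E|<2$ we have $4\sin^2\varphi\to4-E^2$, in agreement with weak disorder perturbation theory.
\end{remark}

\subsection{The conductance}
Let $\mathcal H_L$ be the restriction of $\mathcal H$ to the blocks $1,\dots,L$, and let $P_x$ be the projection onto block $x$. To both ends we attach leads matched to the sample, meaning that their self-energy is $\mu$. A half-line with hopping $|\mu|$ and constant potential $E+2\re\mu$ is such a lead. Following \cite{FL}, set
\begin{equation*}
\mathcal G:=(\mathcal H_L-E-\mu P_1-\mu P_L)^{-1}\,,
\end{equation*}
and define the \emph{transmission eigenvalues} $T_1,\dots,T_W\in(0,1]$ as the squared singular values of the block $2(\im\mu)\mathcal G_{L1}$. We write $g_j:=\sum_iT_i^j$. The \emph{conductance} is $g:=g_1$.

The \emph{DMPK process} with $n$ channels is the diffusion $(T_1,\dots,T_n)$ with generator
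\begin{equation}\label{dmpk}
\cL=\frac2\beta\sum_{i=1}^n\frac1J\frac\partial{\partial\nu_i}\,\nu_i(1+\nu_i)J\frac\partial{\partial\nu_i}\,,\qquad \nu_i:=\frac1{T_i}-1\,,\qquad J:=\prod_{i<j}|\nu_i-\nu_j|^\beta\,.
\end{equation}
Its construction is recalled in Section \ref{sec:prel}. The contacts enter through the constant $L_0:=(\lambda|m|)^{-2}$.

\begin{theorem}[DMPK equation]\label{thm:dmpk}
Fix $\tau>0$, $p\ge1$ and $f\in C_c^\infty(\R^p)$. For $\tau W\le L\le W/\tau$ we have
\begin{equation*}
\E f(g_1,\dots,g_p)=\E^{\mathrm{DMPK}}f(g_1,\dots,g_p)+O_\prec(W^{-1/2})\,.
\end{equation*}
The right-hand side refers to the DMPK process with $W$ channels at time $\kappa L/W$, started from $T_1=\dots=T_W=(\kappa L_0)^{-1}$.
\end{theorem}

\begin{remark}
Since $\cL g\le-g^2$, we have $\E^{\mathrm{DMPK}}g\le W/(\kappa L)$. Thus the laws compared in Theorem \ref{thm:dmpk} are tight, and they have the same limit points.\end{remark}

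\begin{theorem}[Universal conductance fluctuations]\label{thm:ucf}
Fix $\tau\in(0,1/2)$ and let $W^\tau\le L\le W^{1-\tau}$. As $W\to\infty$,
\begin{equation*}
g-\frac W{\kappa(L+L_0)}\;\longrightarrow\;\mathcal N\Big(\frac{\beta-2}{3\beta}\,,\,\frac2{15\beta}\Big)
\end{equation*}
in distribution. Moreover, the Fano factor $1-g_2/g$ converges to $1/3$ in probability.
\end{theorem}

\section{Preliminaries}\label{sec:prel}

\paragraph{Additional notation.}
Set $\theta:=2/\beta-1\in\{0,1\}$ and $\ell_0:=\lceil(\log W)^2\rceil$. We have $\|V\|\prec1$ and
\begin{equation}\label{calS}
\mathcal S(B):=\E[VBV]=\ul B+\frac1W\big(\theta B^T+(\E\xi_d^2-1-\theta)\diag B\big)\,.
\end{equation}
Bounds with respect to $\prec$ may be summed over polynomially many indices, and pass to expectations and conditional expectations for polynomially bounded variables. If $\im A\le0$ and $w\in\C_+$, then $M=(A-w)^{-1}$ satisfies
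\begin{equation}\label{ward}
\im M\ge(\im w)MM^*\,,\qquad\|M\|\le1/\im w\,.
\end{equation}

\paragraph{Cumulant expansion.}
We use the following form of \cite[Lemma 2.4]{HKR} and \cite[Lemma 7.1]{HK}. Let $h$ be an entry of $\sqrt\sigma V$, where $0\le\sigma\le\lambda^2$, and fix $\ell$. If $f$ is smooth and its derivatives of order $\ell+1$ are bounded by $K(1+|h|)^C$, then in the real case
\begin{equation}\label{cum}
\E[hf(h)]=\sum_{k=1}^\ell\frac{\mathcal C_{k+1}(h)}{k!}\E f^{(k)}(h)+O\big(K(\sigma/W)^{(\ell+2)/2}\big)\,.
\end{equation}
In the complex case the $k$-th term is $\sum_{i+j=k}\mathcal C_{i+1,j}(h)\E[\partial^i\bar\partial^jf]/(i!j!)$, with the joint cumulants of $h$ and $\bar h$. Cumulants of order $k$ are $O((\sigma/W)^{k/2})$, and they are the same for all off-diagonal entries.

\paragraph{Scattering matrices.}
Let $1\le n\le W$. A \emph{state} is a unitary matrix
\begin{equation*}
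S=\begin{pmatrix}R&t'\\t&r\end{pmatrix},\qquad R\in\C^{n\times n}\,,\quad r\in\C^{W\times W}\,,
\end{equation*}
which is required to be symmetric if $\beta=1$. By unitarity,
\begin{equation}\label{unit}
t^*t=1-R^*R\,,\quad t't'^*=1-RR^*\,,\quad tt^*=1-rr^*\,,\quad t'^*t'=1-r^*r\,,\quad R^*t'=-t^*r\,.
\end{equation}
For a state we set $g_j:=\tr(t^*t)^j$ and $g:=g_1$. For $s\in[0,1]$ let
\begin{equation*}
w_s:=\mu+(1-s)\lambda^2m\,,\qquad\eta_s:=\im w_s\,.
\end{equation*}
By \eqref{mu} we have $w_0=-E-1/\mu$ and $\eta_1=|\mu|^2\eta_0$. Since $\eta_s$ is affine in $s$,
\begin{equation}\label{kappa}
\int_0^1\frac{\lambda^2}{4\eta_s^2}\,\dd s=\frac{\lambda^2}{4\eta_0\eta_1}=\kappa\,.
\end{equation}

Let $S$ be a state for which $1-r$ is invertible. Define $G$, $A$ and $y$ by
\begin{equation*}
r=1+2\ii\eta_0G\,,\qquad G=(A-w_0)^{-1}\,,\qquad t=2\ii\sqrt{\eta_0}\,Gy\,.
\end{equation*}
Then \eqref{unit} gives $\im A=-yy^*$. For Hermitian $H$ and $w\in\C_+$, the resolvent identity shows that
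\begin{equation*}
\Sigma(H,w):=1+2\ii\,C^*(A+H-w)^{-1}C\,,\qquad C:=\big(y\,,\,\sqrt{\im w}\big)\in\C^{W\times(n+W)}\,,
\end{equation*}
is unitary. The matrices $S$ and $\Sigma(0,w_0)$ have the same last $W$ rows, so $S=\diag(O,1)\Sigma(0,w_0)$ with $O$ unitary. We add a block to the wire through
\begin{equation*}
S(s):=\diag(O,1)\,\Sigma(\sqrt s\lambda V,w_s)\,,\qquad G(s):=(A+\sqrt s\lambda V-w_s)^{-1}\,.
\end{equation*}
Put $X:=\sqrt s\lambda V+s\lambda^2m$ and
\begin{equation*}
\cT:=-X+XG(s)X\,,\qquad U:=\sqrt{\eta_s/\eta_0}\,(1+G\cT)\,,\qquad U':=\sqrt{\eta_s/\eta_0}\,(1+\cT G)\,.
\end{equation*}
By the resolvent identity $G(s)=G+G\cT G$, and the blocks of $S(s)$ are
\begin{equation}\label{step}
R(s)=R+\frac{t'\cT t}{2\ii\eta_0}\,,\qquad t(s)=Ut\,,\qquad t'(s)=t'U'\,,\qquad r(s)=1+2\ii\eta_sG(s)\,.
\end{equation}
Hence $S(s)$ is again a state. Since $(1+GX)^{-1}=1+G\cT=1-G(s)X$, the matrices $\cT$, $U^{\pm1}$ and $U'^{\pm1}$ have norm $O(1+\|V\|^2)$, uniformly in $S$. It follows that \eqref{step} extends by continuity to all states. So do our estimates, which are uniform in $A$. We may therefore always argue as if $A$ were defined.

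Given an initial state $S_0$ independent of the potential, define a Markov chain by
\begin{equation*}
S_{x+1}:=D\,S_x(1)\,D\,,\qquad D:=\diag(1,\mathrm e^{\ii\varphi})\,,
\end{equation*}
where $S_x(s)$ is built with $V=V_{x+1}$. The conjugation by $D$ leaves $R$ unchanged. From $r_{x+1}=\mathrm e^{2\ii\varphi}r_x(1)$ and $1+2\ii\eta_0\mu=\mathrm e^{2\ii\varphi}$ we find
\begin{equation}\label{riccati}
G_{x+1}=\mu+\mu^2G_x(1)\,,\qquad A_{x+1}=-E-(A_x+\lambda V_{x+1})^{-1}\,.
\end{equation}
We write $\E_x$ for the expectation conditional on $S_0,V_1,\dots,V_x$. We assign to $S_x(s)$ the \emph{time}
\begin{equation*}
u:=\frac{\kappa x}W+\int_0^s\frac{\lambda^2}{4W\eta_{s'}^2}\,\dd s'\,.
\end{equation*}
By \eqref{kappa}, $R$ is a continuous function of $u\ge0$.

The \emph{lead state} is given by $n=W$, $A=-E-\mu$, $y=\sqrt{\eta_1}$ and $O=1$. It satisfies $G=m$ and $t^*t=4\eta_0\eta_1|m|^2=(\kappa L_0)^{-1}$. If $S_0$ is the lead state, then \eqref{riccati} and Schur's formula give $G_{L-1}(1)=\mathcal G_{LL}$. Since $\im\mathcal G=\eta_1\mathcal G(P_1+P_L)\mathcal G^*$, we get $t_Lt_L^*=4\eta_1^2\mathcal G_{L1}\mathcal G_{L1}^*$. Thus the eigenvalues of $t_L^*t_L$ are the transmission eigenvalues.

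\paragraph{The DMPK operator.}
Let $\mathbb B$ be the open unit ball of complex $n\times n$ matrices in the operator norm, restricted to symmetric matrices if $\beta=1$. For a function $F$ on $\mathbb B$ define
\begin{equation}\label{hua}
\cL F(R):=\E\,\partial_z\partial_{\bar z}F(R+zZ)\big|_{z=0}\,,\qquad Z:=(1-RR^*)^{1/2}\,\Xi\,(1-R^*R)^{1/2}\,,
\end{equation}
where $\Xi$ is a GOE or GUE matrix with off-diagonal variance one. This is the Laplace--Beltrami operator of the symmetric space $\mathbb B$, and it commutes with the M\"obius automorphisms of $\mathbb B$ \cite{Hua}. On functions of the eigenvalues $T_i$ of $1-R^*R$ it reduces to \eqref{dmpk} \cite{Huf}. The DMPK process is the radial part of the diffusion generated by \eqref{hua}. Direct computation with \eqref{dmpk} gives
\begin{gather}
\cL\log\det(t^*t)=-n(n+\theta)\,,\qquad \cL f(g)=-(g^2+\theta g_2)f'(g)+\frac2\beta(g_2-g_3)f''(g)\,,\label{L1}\\
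\cL g_2=2g^2-4gg_2+O(g)\,,\qquad\cL g_3=6gg_2-6gg_3-3g_2^2+O(g)\,.\label{L2}
\end{gather}
In general $\cL g_j=O(g+g^2)$, and $\cL f(g_1,\dots,g_p)=\sum_j\partial_jf\,\cL g_j+O(g\max_{i,j}|\partial_i\partial_jf|)$.

\section{Proof of Theorems \ref{thm:lyap}, \ref{thm:dmpk} and \ref{thm:ucf}}

\subsection{The effective generator}
We use two kinds of observables, both of which are functions of $R$.
\begin{enumerate}
\item[(A)] $F=f(g_1,\dots,g_p)$ with $p$ fixed. The function $f$ may depend on $W$. On the set $\{0\le g_j\le g\}$, its derivatives of any fixed positive order are $O(\Lambda)$, where $\Lambda=\Lambda(g)=O(1)$. We set $\fg:=1+g$.
\item[(B)] $F=\log\det(t^*t)$, where $n$ is fixed and $t_0$ has rank $n$. We set $\Lambda:=1$ and $\fg:=n$.
\end{enumerate}
In both cases let $\Psi:=W^{-1/2}+\fg/W$. All three theorems follow from the next two results, which are uniform in $x$, $s$ and $S_0$.

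\begin{proposition}\label{prop:gen}
Suppose that $x\ge2\ell_0$ or that $S_0$ is the lead state. Then, at $S_x(s)$,
\begin{equation*}
\frac\dd{\dd u}\E_xF=\E_x[\cL F+\mathcal E]\,,\qquad\mathcal E\prec\Lambda\,(\fg\Psi+\fg^2\Psi^2)+W^{-5}\,,
\end{equation*}
and $\mathcal E=O(W^3)$ surely. If $F$ depends only on $g$, the term $\fg^2\Psi^2$ may be omitted.
\end{proposition}

\begin{lemma}\label{lem:slow}
Suppose that $x\ge\ell_0$ or that $\ul{G_0}-m\prec W^{-1/2}$. With $g$ and $R$ evaluated at $S_x$, and $g(s)$ and $R(s)$ at $S_x(s)$, we have
\begin{equation*}
g(s)-g\prec g\,(W^{-1/2}+g/W)\,,\qquad\hs{R(s)-R}\prec gW^{-1/2}\,.
\end{equation*}
Moreover, the ratio of the values of $1+g$ at any two times during the $3\ell_0$ steps following $x$ is $O_\prec(1)$.
\end{lemma}

We prove these in Sections \ref{sec:gen} and \ref{sec:est}.

\subsection{Proof of Theorem \ref{thm:lyap}}
Fix $n$. Take an initial state with $R_0=0$ and
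\begin{equation*}
r_0=O_1\diag(1_{W-n},0)O_2\,.
\end{equation*}
Here $O_1$ and $O_2$ are independent Haar unitaries if $\beta=2$, while $O_1$ is a Haar unitary and $O_2=O_1^T$ if $\beta=1$. Let $F$ be the observable (B). By \eqref{step} we have $|F(S_L)|\le C\sum_{x\le L}\log(2+\|V_x\|)$. Proposition \ref{prop:gen} and \eqref{L1} therefore give
\begin{equation}\label{drift}
\frac1L\E F(S_L)=-\frac\kappa W\,n(n+\theta)+O_\prec(W^{-3/2})\qquad\text{for all }L\ge W\,.
\end{equation}
We claim that, as $L\to\infty$ at fixed $W$,
\begin{equation}\label{oseledets}
\frac1LF(S_L)\longrightarrow-2(\gamma_1+\dots+\gamma_n)
\end{equation}
in probability. The left-hand side is uniformly integrable by the above bound on $F$. Thus \eqref{drift} and \eqref{oseledets} determine $\gamma_1+\dots+\gamma_n$ for every fixed $n$, and the theorem follows by taking differences.

To prove \eqref{oseledets}, describe a solution of $\mathcal H\psi=E\psi$ in the coordinates
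\begin{equation*}
\alpha_x^+:=\psi_x+\psi_{x+1}/\mu\,,\qquad\alpha_x^-:=\psi_x+\psi_{x+1}/\bar\mu\,.
\end{equation*}
Let $\mathcal M$ be the transfer matrix from $0$ to $L$ in these coordinates. It preserves the current $|\alpha^+|^2-|\alpha^-|^2$. The relation $\alpha_x^-=r_x\alpha_x^+$ is equivalent to $\psi_x=(A_x+E)\psi_{x+1}$, which is propagated by \eqref{riccati}. Hence $\mathcal M$ maps the graph $\mathcal V$ of $r_0$ onto the graph of $r_L$. The induced map $B:\alpha_0^+\mapsto\alpha_L^+$ satisfies
\begin{equation*}
B^*(1-r_L^*r_L)B=1-r_0^*r_0\,.
\end{equation*}
The right-hand side is a projection of rank $n$. Let $\mathcal K$ be its kernel, and let $\mathcal V_0\subset\mathcal V$ be the graph of $r_0$ over $\mathcal K$. The product of the nonzero eigenvalues of $1-r_L^*r_L$ is the principal minor of $(B^*B)^{-1}$ on $\mathcal K^\perp$. By Jacobi's identity for complementary minors,
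\begin{equation*}
F(S_L)=2\log\frac{\vol(B|_{\mathcal K})}{\vol(B)}=2\log\frac{\vol(\mathcal M|_{\mathcal V_0})}{\vol(\mathcal M|_{\mathcal V})}+O(W)\,.
\end{equation*}
Here $\vol$ denotes the product of the singular values, and the last step uses $|\alpha^-|\le|\alpha^+|$ on both graphs.

Since $\mathcal M$ preserves the current, it has a polar decomposition
\begin{equation*}
\mathcal M=\begin{pmatrix}O_3&0\\0&O_4\end{pmatrix}\begin{pmatrix}\cosh\chi&\sinh\chi\\\sinh\chi&\cosh\chi\end{pmatrix}\begin{pmatrix}O_5&0\\0&O_6\end{pmatrix},
\end{equation*}
with unitary $O_i$ and $\chi=\diag(\chi_1\ge\dots\ge\chi_W\ge0)$. If $\beta=1$, we may take $O_6=\overline{O_5}$. The singular values of $\mathcal M$ are $\mathrm e^{\pm\chi_i}$, so $\chi_{W+1-k}/L\to\gamma_k$. The last factor does not change the law of $(\mathcal V_0,\mathcal V)$, and we may omit it. Let $\mathcal V'$ be $\mathcal V_0$ or $\mathcal V$, and let $j$ be its dimension. Then
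\begin{equation*}
d\,\mathrm e^{\chi_1+\dots+\chi_j}\le\vol(\mathcal M|_{\mathcal V'})\le\mathrm e^{\chi_1+\dots+\chi_j}\,,
\end{equation*}
where $d$ is the volume of the orthogonal projection from $\mathcal V'$ to the span of $(\f e_1,\f e_1),\dots,(\f e_j,\f e_j)$. The function $d^2$ is real-analytic in $O_1,O_2$ and nonzero at $O_1=O_2=1$. So $d>0$ almost surely, and its law does not depend on $L$. This proves \eqref{oseledets}.\qed

\subsection{Proof of Theorem \ref{thm:dmpk}}
Let $n=W$ and $F=f(g_1,\dots,g_p)$. We may take $\Lambda=\f 1(g\le C)$, and we have $\cL F=O(1)$. Since $r$ and $R$ have the same singular values, $F$ and $\cL F$ may equally be evaluated at $r$.

Let $\Phi_u$ be the random map that sends $r_0$ to the value of $r$ at time $u$. It is a composition of Cayley transforms, translations by the $V_x$ and phase rotations, and hence a M\"obius automorphism of $\mathbb B$. Let $\mathsf r_v$ be a diffusion with generator $\cL$, independent of the potential and started from the value $1+2\ii\eta_0m$ of $r$ in the lead state. We complete $\mathsf r_v$ to a state by $R=-r^*$, $t=(1-rr^*)^{1/2}$ and $t'=(1-r^*r)^{1/2}$. Define
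\begin{equation*}
h(u,v):=\E F(\Phi_u(\mathsf r_v))\,.
\end{equation*}
We have to compare $h(u_*,0)$ with $h(0,u_*)$, where $u_*:=\kappa L/W$.

Since $\cL$ commutes with $\Phi_u$, we have $\partial_vh=\E(\cL F)(\Phi_u(\mathsf r_v))$. For $u\ge u_1:=2\ell_0\kappa/W$, Proposition \ref{prop:gen} shows that $\partial_uh$ is equal to the same expression up to $O_\prec(W^{-1/2})$. Integrating along $u+v=u_*$ gives
\begin{equation*}
h(u_*,0)=h(u_1,u_*-u_1)+O_\prec(W^{-1/2})\,.
\end{equation*}

It remains to remove the first $2\ell_0$ steps. The function $\tr r$ is holomorphic, so $\tr\mathsf r_v$ is a martingale. By \eqref{hua} its quadratic variation is $O(Wv)$. Hence the initial state given by $\mathsf r_{u_*-u_1}$ satisfies $\ul{G_0}-m\prec W^{-1/2}$, and Lemma \ref{lem:slow} applies from $x=0$. Fix a small $\varepsilon>0$. If initially $g>W^\varepsilon$, then with high probability $F$ vanishes at both times $0$ and $u_1$. Otherwise each $g_j$ changes by $O_\prec(W^{2\varepsilon-1/2})$ between these times. For $j\ge2$ this follows from the bound on $\hs{R(s)-R}$ and $\hs{t^*t}^2\le g$. Therefore
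\begin{equation*}
h(u_1,u_*-u_1)=h(0,u_*-u_1)+O_\prec(W^{-1/2})=h(0,u_*)+O_\prec(W^{-1/2})\,,
\end{equation*}
where the last step uses $\cL F=O(1)$.\qed

\subsection{Proof of Theorem \ref{thm:ucf}}
Let $S_0$ be the lead state. We shift the time so that it runs from $u_0:=\kappa L_0/W$, the initial value of $1/g$, to $u_*:=\kappa(L+L_0)/W$. Fix a smooth, strictly increasing function $b\ge1$ on $[0,\infty)$ with $b(a)=a$ for $a\ge2$. Define the truncated resistance
\begin{equation*}
\rho:=\frac{8u_*}{b(8u_*g)}\,.
\end{equation*}
It is equal to $1/g$ whenever $\rho\le4u_*$. Moreover $\rho\le8u_*$, $\fg\rho=O(1)$, and the $j$-th derivative of $\rho$ in $g$ is $O(\rho^{j+1})$.

\paragraph{Ohm's law.}
By Lemma \ref{lem:slow}, the change of $\rho$ within one step is $O_\prec(u_*W^{-1/2}+W^{-1})$. Stop the chain at the first $x$ with $\rho(S_x)>2u_*$. Before this time, \eqref{L1} gives $\cL\rho=1+O(u_*)$ throughout each step, with high probability. Proposition \ref{prop:gen} with $\Lambda=\rho^2$ then yields
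\begin{equation*}
\E_x\big[\rho(S_{x+1})-\rho(S_x)\big]=\frac\kappa W\big(1+O_\prec(u_*)\big)\,.
\end{equation*}
Burkholder's inequality for the martingale part shows that, up to the stopping time,
\begin{equation}\label{ohm}
\rho-u\prec\sqrt L\,(u_*W^{-1/2}+W^{-1})+u_*^2\prec u_*W^{-\tau/2}\,.
\end{equation}
Hence with high probability the chain is not stopped, so that $\rho=1/g$ and \eqref{ohm} hold for all $u\le u_*$.

\paragraph{The second and third moments.}
Let $\alpha_j:=g_j\rho$. From \eqref{L1} and \eqref{L2} we get, on the event $\rho\le4u_*$,
\begin{equation*}
\cL\alpha_2=g\,(2-3\alpha_2)+O(1)\,,\qquad\cL\alpha_3=g\,(6\alpha_2-3\alpha_2^2-5\alpha_3)+O(1)\,.
\end{equation*}
For $u\ge W^{-\tau/4}u_*$ we have $ug-1\prec W^{-\tau/4}$ by \eqref{ohm}, and $\Psi\prec W^{-\tau/2}$. Apply Proposition \ref{prop:gen} to the bounded observable $F=(\alpha_2-2/3)^2$, with $\Lambda=\rho$. Since $u\le u_*=o(1)$, we obtain
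\begin{equation*}
u\frac\dd{\dd u}\E F=-6\,\E F+o(1)\,.
\end{equation*}
So $\E F=o(1)$ uniformly for $u\ge W^{-\tau/8}u_*$. In this range, $F=(\alpha_3-8/15)^2$ satisfies $u\frac\dd{\dd u}\E F=-10\,\E F+o(1)$ by the same argument. We conclude that
\begin{equation}\label{lln}
\alpha_2\to2/3\,,\qquad\alpha_3\to8/15\qquad\text{in }L^2\text{, uniformly for }W^{-\tau/16}u_*\le u\le u_*\,.
\end{equation}
This proves the claim on the Fano factor.

\paragraph{The fluctuations.}
Fix $a\in\R$ and let $F:=\exp(\ii a(\rho-u)/u_*^2)$. This observable depends only on $g$ and $u$, and we may take $\Lambda=\rho^2/u_*^2$. Thus $\mathcal E\prec u_*^{-1}(W^{-1/2}+L^{-1})$. On the event $\rho\le4u_*$, \eqref{L1} gives
\begin{equation*}
(\partial_u+\cL)F=\bigg(\frac{\ii a\theta\alpha_2\rho}{u_*^2}-\frac{2a^2(\alpha_2-\alpha_3)\rho^3}{\beta u_*^4}+O(1)\bigg)F\,.
\end{equation*}
We insert \eqref{ohm} and \eqref{lln}. For $u\le W^{-\tau/16}u_*$ we do not need \eqref{lln}, since then $\rho=o(u_*)$. The result is
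\begin{equation*}
\frac\dd{\dd u}\E F=\bigg(\frac{2\ii a\theta u}{3u_*^2}-\frac{4a^2u^3}{15\beta u_*^4}\bigg)\E F+o(1/u_*)\,,\qquad\E F\big|_{u=u_0}=1\,.
\end{equation*}
At $u=u_*$ we find $\E F\to\exp(\ii a\theta/3-a^2/(15\beta))$. Hence $(\rho-u_*)/u_*^2$ converges in distribution to $\mathcal N(\theta/3,2/(15\beta))$. The theorem follows, because $g-1/u_*=-(\rho-u_*)/(\rho u_*)$ with high probability and $\rho/u_*\to1$.\qed

\section{Proof of Proposition \ref{prop:gen}}\label{sec:gen}

In this section $G$, $R$, $t$, $t'$ and $r$ are evaluated at $S_x(s)$. In case (A) set $\Pi:=tt^*$ and $\Pi':=t'^*t'$. In case (B) let $\Pi$ and $\Pi'$ be the projections onto the ranges of these two matrices. In both cases $0\le\Pi,\Pi'\le1$ and $\Pi r=r\Pi'$. The probabilistic input is the following result, proved in Section \ref{sec:est}.

\begin{proposition}\label{prop:est}
Under the assumptions of Proposition \ref{prop:gen}, for $i=1,2$ and fixed $j\ge1$,
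\begin{gather}
\ul G-m\prec W^{-1}\,,\qquad G-m=O_\prec(W^{-1/2})\,,\label{estG}\\
\Pi+\Pi'=O_\prec(\fg/W)\,,\qquad\tr\Pi\Pi'\prec\fg^2/W\,,\qquad\tr\Pi^jr^i\prec\fg\Psi\,.\label{estP}
\end{gather}
\end{proposition}

\subsection{The structure of the derivatives}
Regard $R$ as a function of $H:=\sqrt s\lambda V$ and $s$. By the definition of $\Sigma$, its $k$-th derivative in a Hermitian direction $\Delta$, and its derivative in $s$ at fixed $H$, are
\begin{equation}\label{dR}
\partial_\Delta^kR=\frac{(-1)^kk!}{2\ii\eta_s}\,t'\Delta(G\Delta)^{k-1}t\,,\qquad\partial_sR=-\frac{\lambda^2m}{2\ii\eta_s}\,t't\,.
\end{equation}
Consider a derivative of $F(R)$ in directions $t'\Delta_1t,\dots,t'\Delta_kt$. It is a sum of $O(1)$ terms, each of which is a coefficient $O(\Lambda)$ times a product of traces. In these traces the matrices $\Delta_i$ or $\Delta_i^*$ alternate with \emph{links}
\begin{equation*}
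N\in\{\Pi^j,\ \Pi'^j,\ \Pi^jr,\ r^*\Pi^j:j\ge1\}\,.
\end{equation*}
In case (A) this follows by differentiating $\tr(1-R^*R)^j$ and using \eqref{unit}; for example $t(t^*t)^{j-1}R^*t'=-\Pi^jr$. In case (B) it follows by writing $F=\log\det\left(\begin{smallmatrix}1&R^*\\R&1\end{smallmatrix}\right)$, because
\begin{equation*}
t(t^*t)^{-1}t^*=\Pi\,,\qquad t'^*(t't'^*)^{-1}t'=\Pi'\,,\qquad t(t^*t)^{-1}R^*t'=-\Pi r\,.
\end{equation*}
In a purely holomorphic derivative all links are of the form $\Pi^jr$, and we call such links \emph{holomorphic}. They are symmetric if $\beta=1$.

With $Q:=\Pi+\Pi'$, every link satisfies
\begin{equation}\label{link}
\|N\|\le1\,,\qquad|\langle\f v,N\f w\rangle|^2\le\langle\f v,Q\f v\rangle\langle\f w,Q\f w\rangle\,,\qquad N_{ab}\prec\fg/W\,.
\end{equation}
A holomorphic link has the form $\Pi^{1/2}B\Pi'^{1/2}$ with $\|B\|\le1$. Using $G=(r-1)/(2\ii\eta_s)$ and Proposition \ref{prop:est}, we find for holomorphic links $N,N'$ that
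\begin{equation}\label{hol}
|\tr N|+|\tr NG|+|\tr(N\diag G)|\prec\fg\Psi\,,\qquad|\tr NN'|\le\tr\Pi\Pi'\prec\fg^2/W\,.
\end{equation}

The derivative of $\E_xF$ in $s$ is $\E_x[\partial_sF+(2s)^{-1}\partial_HF]$, and we expand the second term by \eqref{cum}. All derivatives of $F$ in the entries of $H$ are surely $O(1)$, by \eqref{dR} and $\|N\|\le1$. For a large fixed $\ell$ we therefore get
\begin{equation}\label{expand}
\frac\dd{\dd s}\E_xF=\E_x\bigg[\partial_sF+\frac{\lambda^2}2\widetilde\E\,\partial_{\widetilde V}^2F+\sum_{k=3}^\ell Y_k\bigg]+O(W^{-6})\,.
\end{equation}
Here $\widetilde V$ is an independent copy of $V$, with expectation $\widetilde\E$, and $Y_k$ collects the cumulants of order $k$. Since $\dd u/\dd s=\lambda^2/(4W\eta_s^2)$, we have to show that the bracket equals $\cL F\,\dd u/\dd s$ up to $O_\prec(\Lambda(\fg\Psi+\fg^2\Psi^2)/W)$. The sure bound on $\mathcal E$ is clear from \eqref{expand}. From now on we omit the common factor $\Lambda$.

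\subsection{The second order}
We split the first two terms of \eqref{expand} into three parts.

\emph{First derivatives in $R$.} By \eqref{dR}, these add up to a combination of the traces $\tr N(\mathcal S(G)-m)$, with $N$ holomorphic, and their complex conjugates. Recall that $G^T=G$ if $\theta=1$. By \eqref{calS}, \eqref{estG} and \eqref{hol}, each trace is $O_\prec(\fg\Psi/W)$.

\emph{Mixed second derivatives in $R$.} These are equal to
\begin{equation*}
\frac{\lambda^2}{4\eta_s^2}\,\widetilde\E\,\partial_z\partial_{\bar z}F(R+z\,t'\widetilde Vt)\big|_{z=0}\,.
\end{equation*}
This depends only on the covariance $\widetilde\E[Z\otimes\bar Z]$ of $Z:=\sqrt W\,t'\widetilde Vt$. Suppose first that $\E\xi_d^2=2/\beta$. Then by \eqref{unit}, and $t'=t^T$ for $\beta=1$, this covariance is the same as in \eqref{hua}, and we obtain exactly $\cL F\,\dd u/\dd s$. Any other value of $\E\xi_d^2$ adds terms $W^{-1}\sum_aN_{aa}N'_{aa}\prec\fg^2/W^2\le\fg\Psi/W$.

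\emph{Holomorphic second derivatives in $R$, and their conjugates.} These are combinations of
\begin{equation*}
\widetilde\E\,\tr(N\widetilde V)\tr(N'\widetilde V)\prec\frac{\fg^2}{W^2}\,,\qquad
\widetilde\E\,\tr(N\widetilde VN'\widetilde V)=\frac{\tr N\tr N'}W+O_\prec\Big(\frac{\fg^2}{W^2}\Big)\prec\frac{\fg^2\Psi^2}W\,,
\end{equation*}
where $N,N'$ are holomorphic and we used \eqref{link} and \eqref{hol}. The function $g=n-\tr R^*R$ has no holomorphic second derivative. So the second expression does not occur if $F$ depends only on $g$.

\subsection{The higher cumulants}
The term $Y_k$ is a combination of sums of monomials over $a\ne b$, or over $a=b$, with coefficients $O(W^{-k/2})$ that do not depend on $a,b$. Each monomial is a product of $k$ entries of links, of $G$ and of $G^*$, and it contains at least one link. For $a\ne b$, each of the indices $a$ and $b$ occurs $k$ times. By \eqref{link} every monomial is $O_\prec(\fg/W)$. Hence the terms with $a=b$, and all terms with $k\ge5$, contribute $O_\prec(\fg W^{-3/2})$. In the remaining terms we may add the pairs $a=b$ to the sum at the same cost.

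Let $k=4$. A monomial with two links, or with an off-diagonal entry of $G$ or $G^*$, is $O_\prec(\fg\Psi/W)$, which is enough. The only other monomial, up to conjugation and the exchange of $a$ and $b$, is $N_{aa}G_{aa}G_{bb}^2$ with $N$ holomorphic. By \eqref{estG} and \eqref{hol},
\begin{equation*}
\frac1{W^2}\sum_{a,b}N_{aa}G_{aa}G_{bb}^2=\frac{m^3}W\tr N+O_\prec(\fg W^{-3/2})\prec\frac{\fg\Psi}W\,.
\end{equation*}

Let $k=3$. It suffices to show that the sum of each monomial is $O_\prec(\fg)$. By parity, the number of off-diagonal factors is one or three. If it is three, we bound a link by $\fg/W$ and apply the Cauchy--Schwarz inequality to the other two factors, whose Hilbert--Schmidt norms are $O(\sqrt W)$. If it is one, the sum has the form $\langle\f d,B\f d'\rangle$. Here $\|B\|=O(1)$, and the vectors $\f d,\f d'$ consist of diagonal entries and have norm $O(\sqrt W)$. If one of them comes from a link, its norm is $O_\prec(\fg W^{-1/2})$ and we are done. Otherwise $B$ is a link, after exchanging $a$ and $b$ if necessary. By \eqref{estG}, the vectors $\f d$ and $\f d'$ are then within distance $O_\prec(1)$ of $m$ or $\bar m$ times $(1,\dots,1)$. The isotropic bound in \eqref{estP} gives $\langle\f d,Q\f d\rangle+\langle\f d',Q\f d'\rangle\prec\fg$, and \eqref{link} concludes the proof.\qed

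\section{Proof of Proposition \ref{prop:est} and Lemma \ref{lem:slow}}\label{sec:est}

\subsection{The self-consistent equation}
Let $A$ be a deterministic matrix with $\im A\le0$, and let $H:=\sqrt\sigma V$ with $0\le\sigma\le\lambda^2$. For $w\in\C_+$ define
\begin{equation*}
M(w):=(A-w)^{-1}\,,\qquad\hG\equiv\hG(w):=(A+H-w)^{-1}\,,\qquad Y:=\hG(A-w)=1-\hG H\,.
\end{equation*}
The next result is a version of \cite[Theorem 1.5]{HKR}, and it is proved by the same method. We only need $\im w\asymp1$, but we allow a non-Hermitian $A$ and an additional factor $A-w$, whose norm is arbitrary. Errors in terms of the Hilbert--Schmidt norm of the test matrix were introduced in \cite{CES}.

\begin{proposition}\label{prop:sce}
Uniformly in $A$, in deterministic $B$, and in $w$ in a fixed compact subset of $\C_+$,
\begin{equation*}
\cD:=\tr\big[B(H+\sigma\ul\hG)Y\big]\prec W^{-1/2}\hs B\,.
\end{equation*}
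\end{proposition}

\begin{proof}
Let $\hs B=1$ and fix $p$. We have $\|\hG\|=O(1)$, $\|Y\|\prec1$ and $\partial_\Delta Y=-\hG\Delta Y$. In $\E|\cD|^{2p}$, write one factor $\cD$ as $\sum_{a,b}H_{ab}(YB)_{ba}+\sigma\ul\hG\tr BY$, and apply \eqref{cum} to $H_{ab}$. The derivatives of any fixed order are $O(W^p(1+\|H\|)^{4p})$, so the remainder is $O(W^{-p})$ for large enough $\ell$.

The term with a single derivative, acting on $Y$, combines with $\sigma\ul\hG\tr BY$ to give
\begin{equation*}
\sigma\tr\big[B(\ul\hG-\mathcal S(\hG))Y\big]\prec\hs{\ul\hG-\mathcal S(\hG)}=O(W^{-1/2})\,,
\end{equation*}
multiplied by the remaining $2p-1$ factors. In any other term there are $k\ge1$ derivatives, and $q$ of the factors $\cD,\bar\cD$ are differentiated. Such a term is bounded by $CW^{-(k+1)/2}\E[\Theta|\cD|^{2p-1-q}]$, where
\begin{equation*}
\Theta:=\sum_{a,b}|\partial^{l_0}(YB)_{ba}|\prod_{i=1}^q|\partial^{l_i}\cD|\,,\qquad l_0+\dots+l_q=k\,,\quad l_1,\dots,l_q\ge1\,,
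\end{equation*}
and $\partial$ denotes a derivative in $H_{ab}$ or $H_{ba}$. We claim that $\Theta\prec W^{(k-q)/2}$.

Let $K$ run over the three matrices $YB$, $YB(H+\sigma\ul\hG)\hG$ and $W^{-1/2}\hG^2$, and set
\begin{equation*}
o_{ab}:=\sum_K(|K_{ab}|+|K_{ba}|)\,,\qquad d_{ab}:=o_{ab}+o_{aa}+o_{bb}\,.
\end{equation*}
Since $\hs K\prec1$, we have $\sum_{a,b}o_{ab}^2\prec1$, $\sum_{a,b}d_{ab}^2\prec W$ and $d_{ab}\prec1$. Differentiating, and using $\tr BY\prec\sqrt W$, we find
\begin{gather*}
|(YB)_{ba}|+|\partial\cD|\prec o_{ab}\,,\qquad|\partial^l(YB)_{ba}|+|\partial^{l+1}\cD|\prec d_{ab}\quad(l\ge1)\,,\\
|\partial^2(YB)_{ba}|\prec o_{ab}+d_{ab}(|\hG_{ab}|+|\hG_{ba}|)\,.
\end{gather*}
The last bound holds because each term of this derivative contains an off-diagonal factor if $a\ne b$. If $k=q$, then $\Theta\prec\sum o_{ab}^2\prec1$. If $k=q+1$, then $q\ge1$ and $\Theta\prec\sum o_{ab}d_{ab}\prec\sqrt W$. If $k=q+2$, then $\Theta\prec W$; for $q\ge1$ this follows from $\sum d_{ab}^2\prec W$, and for $q=0$ from the bound on $\partial^2(YB)_{ba}$. If $k\ge q+3$, then $\Theta\prec\sum d_{ab}\prec W^{3/2}$. This proves the claim, and hence
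\begin{equation*}
\E|\cD|^{2p}\prec\sum_{q=0}^{2p-1}W^{-(q+1)/2}\,\E|\cD|^{2p-1-q}\,.
\end{equation*}
H\"older's inequality gives $\E|\cD|^{2p}\prec W^{-p}$, and Markov's inequality completes the proof.
\end{proof}

Let $\omega\equiv\omega(w):=w+\sigma\ul{\hG(w)}$. By the resolvent identity,
\begin{equation*}
\hG-M(\omega)=-M(\omega)(H+\sigma\ul\hG)\,Y\,M(w)\,.
\end{equation*}
The matrices $(A-w_0)M(\omega)$ and $M(w)(A-w_0)$ are bounded. Proposition \ref{prop:sce} therefore gives
\begin{equation}\label{subord}
\ul{\hG(w)}=\ul{M(\omega)}+O_\prec(W^{-1})\,,\qquad(A-w_0)\big(\hG(w)-M(\omega)\big)(A-w_0)=O_\prec(W^{-1/2})\,.
\end{equation}
Here we first apply the proposition on a polynomially fine net of deterministic pairs $(w,\omega)$, and then use Lipschitz continuity. This also shows that \eqref{subord} holds simultaneously for all $w$ in a fixed compact set. By Cauchy's formula, it may be differentiated in $w$.

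\subsection{The effect of one block}

\begin{lemma}\label{lem:one}
There are constants $c_0>0$ and $q_0<1$ with the following property. Let $S$ be a deterministic state with $|\delta|\le c_0$, where $\delta:=\ul G-m$. Let $s\in[0,1]$ and $\zeta:=W^{-1/2}+|\delta|$.
\begin{enumerate}
\item We have $\ul{G(s)}-m\prec|\delta|+W^{-1}$ and $|\mu|^2|\ul{G(1)}-m|\le q_0|\delta|+O_\prec(W^{-1})$.
\item We have $\cT=O_\prec(\zeta)$.
\item There are random scalars $q,q'=O(1)$ such that
\begin{equation*}
U'U=q+O_\prec(\zeta)\,,\qquad U'r(s)U=q^2r+q'+O_\prec(\zeta)\,.
\end{equation*}
If $s=1$, then $|q|\le q_0$ with high probability.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\sigma=s\lambda^2$, so that $G=M(w_0)$ and $G(s)=\hG(w_s)$. With $\delta(s):=\ul{G(s)}-m$ we have $\omega:=\omega(w_s)=w_0+\sigma\delta(s)$. The first estimate of \eqref{subord} and its derivative read
\begin{equation}\label{stab}
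\big(1-\sigma\ul{M(\omega)G}\big)\delta(s)=\delta+O_\prec(W^{-1})\,,\qquad\big(1-\sigma\ul{M(\omega)^2}\big)\omega'(w_s)=1+O_\prec(W^{-1})\,.
\end{equation}
By \eqref{ward}, \eqref{subord} and $\im\omega=\eta_s+\sigma\im\ul{G(s)}$, we have $\sigma\ul{M(\omega)M(\omega)^*}\le1$ with high probability. Moreover, if $c_0$ is small,
\begin{equation*}
\sigma\ul{GG^*}\le\lambda^2(\im m+c_0)/\eta_0\le1-|\mu|^2/2\,.
\end{equation*}
By the Cauchy--Schwarz inequality, the first bracket in \eqref{stab} is bounded away from zero. This gives $|\delta(s)|\le C|\delta|+O_\prec(W^{-1})$, which is the first claim of (i).

Consequently both brackets in \eqref{stab} are equal to $1-\sigma\ul{G^2}+O(c_0)$ with high probability. We have $\re\ul{G^2}=\ul{GG^*}-2\ul{(\im G)^2}$ and $\ul{(\im G)^2}\ge(\im\ul G)^2$. For $s=1$ and small $c_0$, the real parts of both brackets are therefore at least
\begin{equation*}
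1-\frac{\lambda^2\im m}{\eta_0}+2\lambda^2(\im m)^2-O(c_0)\ge|\mu|^2+\lambda^2(\im m)^2\,.
\end{equation*}
This proves the second claim of (i), and also $|\mu|^2|\omega'(w_1)|\le q_0$, for some constant $q_0<1$.

Next, let $\cT(w):=(A-w_0)(\hG(w)-G)(A-w_0)$ and $z(w):=\omega(w)-w_0$. The second estimate of \eqref{subord} says that
\begin{equation*}
\cT(w)=z+z^2M(w_0+z)+O_\prec(W^{-1/2})\,.
\end{equation*}
At $w=w_s$ we have $\cT(w_s)=\cT$ and $z\prec\zeta$, which gives (ii). Differentiating at $w_s$ yields
\begin{equation*}
U'U=\frac{\eta_s}{\eta_0}\cT'(w_s)=\frac{\eta_s}{\eta_0}z'+O_\prec(\zeta)\,,\qquad
U'G(s)U=\frac{\eta_s}{2\eta_0}\cT''(w_s)=\frac{\eta_s}{\eta_0}\Big(\frac{z''}2+z'^2G\Big)+O_\prec(\zeta)\,.
\end{equation*}
Since $r(s)=1+2\ii\eta_sG(s)$ and $r=1+2\ii\eta_0G$, we get (iii) with $q:=\eta_s\omega'(w_s)/\eta_0$.
\end{proof}

\subsection{Global stability}
To apply Lemma \ref{lem:one}, we need to know that the chain reaches the region $|\delta|\le c_0$ from any state. Let $\mathcal F$ be the set of holomorphic functions $f$ on $\C_+$ with $\im f(w)\ge|f(w)|^2\im w$. It is compact for locally uniform convergence. Consider the equations
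\begin{equation}\label{orbit}
\tilde f_x(w)=f_x\big(w+\lambda^2\tilde f_x(w)\big)\,,\qquad f_{x+1}(-E-1/w)=w+w^2\tilde f_x(w)\,.
\end{equation}

\begin{lemma}\label{lem:global}
There are constants $C,c>0$ such that, if $f_1,\tilde f_1,\dots,f_K,\tilde f_K\in\mathcal F$ satisfy \eqref{orbit}, then $|\tilde f_K(\mu)-m|\le C\mathrm e^{-cK}$.
\end{lemma}

\begin{proof}
We may assume $K\ge3$. Starting from $\mu_K:=\mu$, define backwards in $x$
\begin{equation*}
p_x:=\tilde f_x(\mu_x)\,,\qquad\mu_{x-1}:=-(E+\lambda^2p_x+\mu_x)^{-1}\in\C_+\,.
\end{equation*}
By \eqref{orbit} we have $p_x=f_x(\mu_x+\lambda^2p_x)=\mu_{x-1}+\mu_{x-1}^2p_{x-1}$. We may assume that $p_1\ne0$, since otherwise $p_2\ne0$ and we can discard the first index. Define $\mu'$ by $1/p_1=-E-\lambda^2p_1-\mu_1-\mu'$. Since $f_1\in\mathcal F$, we have $\im p_1>0$ and $\im\mu'\ge0$.

Let $\mathsf A$ be the adjacency matrix of the path $1,\dots,K$, and define the symmetric matrix
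\begin{equation*}
\Gamma:=\big(\mathsf A-E-\lambda^2\diag(p)-\mu'P_1-\mu P_K\big)^{-1}\,.
\end{equation*}
Schur's formula gives $\Gamma_{11}=p_1$ and $\Gamma_{xx}=\mu_{x-1}+\mu_{x-1}^2\Gamma_{x-1,x-1}$, so that $\Gamma_{xx}=p_x$ for all $x$. Taking imaginary parts yields $\im p_x\ge\lambda^2\sum_y|\Gamma_{xy}|^2\im p_y$. As $\Gamma_{1x}=p_1\prod_{y<x}(-\mu_y)\ne0$, all $\im p_x$ are positive. By the Schur test, as in \cite{AEK}, the matrix $\mathsf F_{xy}:=\lambda^2|\Gamma_{xy}|^2$ has norm at most one. In particular $|\Gamma_{xy}|\le1/\lambda$. The same applies to $\Gamma^0_{xy}:=m(-\mu)^{|x-y|}$, which corresponds to $p\equiv m$ and $\mu'=\mu$, and to $\mathsf F^0_{xy}:=\lambda^2|\Gamma^0_{xy}|^2$.

The resolvent identity for $\Gamma-\Gamma^0$ gives
\begin{equation*}
(1-\mathsf K)(p-m)=\f b\,,\qquad\mathsf K_{xy}:=\lambda^2\Gamma_{xy}\Gamma^0_{xy}\,,\qquad b_x:=(\mu'-\mu)\Gamma_{1x}\Gamma^0_{1x}\,.
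\end{equation*}
The first row of the equation defining $\Gamma$ shows that $\mu'\Gamma_{1x}=O(1)$. Hence $b_x=O(|\mu|^x)$. We have $|\mathsf K_{xy}|\le\frac12(\mathsf F_{xy}+\mathsf F^0_{xy})$, and on the diagonal
\begin{equation*}
\tfrac12(\mathsf F_{xx}+\mathsf F^0_{xx})-\re\mathsf K_{xx}=\tfrac12\lambda^2|p_x-\bar m|^2\ge\tfrac12\lambda^2(\im m)^2\,.
\end{equation*}
Therefore $\re\langle\f v,(1-\mathsf K)\f v\rangle\ge\frac12\lambda^2(\im m)^2|\f v|^2$ for all $\f v$. Since $\mathsf K_{xy}=O(|\mu|^{|x-y|})$, conjugation by $\diag(\mathrm e^{cx})$ changes $\mathsf K$ by $O(c)$ in norm. For small $c$ the conjugated operator $1-\mathsf K$ thus has a bounded inverse, and $\sum_x\mathrm e^{2cx}|p_x-m|^2=O(1)$. The term $x=K$ gives the claim.
\end{proof}

\subsection{Conclusion of the proofs}
We apply the preceding results to each step of the chain, conditionally on the past.

\paragraph{The Green function.}
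Let $\delta_x:=\ul{G_x}-m$. By \eqref{ward}, the functions
\begin{equation*}
f_x(w):=\ul{(A_x-w)^{-1}}\,,\qquad\tilde f_x(w):=\ul{(A_x+\lambda V_{x+1}-w)^{-1}}
\end{equation*}
belong to $\mathcal F$. They satisfy the second equation of \eqref{orbit} by \eqref{riccati}. They satisfy the first one up to $O_\prec(W^{-1})$ on compact sets, by \eqref{subord}. Moreover, $\delta_{x+1}=\mu^2(\tilde f_x(\mu)-m)$.

Choose a constant $K$ such that $C\mathrm e^{-cK}<c_0/2$ in Lemma \ref{lem:global}. By compactness of $\mathcal F$, the bound $|\tilde f_K(\mu)-m|\le c_0$ remains true if the first equation of \eqref{orbit} holds only up to a sufficiently small constant error on a sufficiently large compact set. Hence, for each $x\ge K$, we have $|\delta_x|\le c_0$ with high probability. By Lemma \ref{lem:one} (i), $|\delta_{x+1}|\le q_0|\delta_x|+O_\prec(W^{-1})$ whenever $|\delta_x|\le c_0$. Iterating this over the last $\ell_0-K$ steps gives
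\begin{equation*}
\delta_x\prec W^{-1}\qquad\text{for }x\ge\ell_0\,.
\end{equation*}
If $\delta_0\prec W^{-1/2}$, iterating from $x=0$ gives $\delta_x\prec|\delta_0|+W^{-1}$ for $x\le\ell_0$ as well. In either case Lemma \ref{lem:one} applies with $\zeta\prec W^{-1/2}$. In particular,
\begin{equation*}
G_{x+1}-m=\mu^2(G_x-m+G_x\cT G_x)=\mu^2(G_x-m)+O_\prec(W^{-1/2})\,.
\end{equation*}
So $G_x-m=O_\prec(W^{-1/2})$ for $x\ge2\ell_0$, and for all $x$ if $G_0=m$. Lemma \ref{lem:one} (i) and (ii) extend both bounds to $G_x(s)$. This proves \eqref{estG}.

\paragraph{Proof of Lemma \ref{lem:slow}.}
Insert \eqref{step} into $t(s)^*t(s)=1-R(s)^*R(s)$ and use \eqref{unit}. This gives
\begin{equation*}
t^*U^*Ut=t^*\Big(1+\frac{\im(r\cT)}{\eta_0}-\frac{\cT^*t'^*t'\cT}{4\eta_0^2}\Big)t\,.
\end{equation*}
Let $\f a,\f a'$ be unit vectors in the range of $t$ that are determined by the past. Since $\cT=O_\prec(W^{-1/2})$, the singular value decomposition of $t'$ shows that $|t'\cT\f a|^2\prec g/W$. Therefore
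\begin{equation}\label{isom}
\langle U\f a,U\f a'\rangle=\langle\f a,\f a'\rangle+O_\prec(W^{-1/2}+g/W)\,.
\end{equation}
The same holds for $U'^*$ on the range of $t'^*$. Summing \eqref{isom} over the singular vectors of $t$ gives the bound on $g(s)-g$. The bound on $\hs{R(s)-R}$ follows from \eqref{step} and the singular value decompositions of $t$ and $t'$.

Finally, $\|U^{\pm1}\|\prec1$ implies that $g(s)/g$ and its inverse are $O_\prec(1)$. So in one step $(1+g)^{-1}$ changes by $O_\prec(W^{-1/2}(1+g)^{-1}+W^{-1})$. We sum this over $3\ell_0$ steps and use $g\le W$ to obtain the last claim.\qed

\paragraph{The open channels.}
It remains to prove \eqref{estP} at $S_x(s)$. If $S_0$ is the lead state and $x<2\ell_0$, then $W\prec\fg$ by Lemma \ref{lem:slow}, and \eqref{estP} follows from $\|\Pi\|,\|\Pi'\|\le1$. So let $x\ge2\ell_0$, and denote quantities at step $x-\ell_0$ by the subscript $\circ$. Fix $\varepsilon\in(0,1/2)$. On the event $g_\circ>W^{1-\varepsilon}$, the same trivial argument gives \eqref{estP} up to a factor $W^\varepsilon$. As $\varepsilon$ is arbitrary, we may assume that $g_\circ\le W^{1-\varepsilon}$.

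Let $\f a_\circ$ and $\f b_\circ$ be unit vectors in the ranges of $t_\circ$ and $t_\circ'^*$, determined by $S_\circ$. We propagate them in the same way as $t$ and $t'$, by $\f a\mapsto\mathrm e^{\ii\varphi}U\f a$ and $\f b^*\mapsto\mathrm e^{\ii\varphi}\f b^*U'$, with no phase in the last, partial step. By \eqref{isom} and Lemma \ref{lem:slow}, scalar products between two vectors of the same kind are preserved up to $O_\prec(W^{-\varepsilon})$ throughout. Let $\f v$ be a deterministic unit vector. By Lemma \ref{lem:one} (ii) and (iii), a full step acts as follows, up to errors $O_\prec(W^{-1/2})$:
\begin{equation*}
|\langle\f v,\f a\rangle|\mapsto|\mu||\langle\f v,\f a\rangle|\,,\qquad
|\langle\f b,\f a\rangle|\mapsto|q||\langle\f b,\f a\rangle|\,,\qquad
|\langle\f b,r\f a\rangle|\mapsto\big|q^2\langle\f b,r\f a\rangle+q'\langle\f b,\f a\rangle\big|\,.
\end{equation*}
The quantity $|\langle\f v,\f b\rangle|$ behaves like $|\langle\f v,\f a\rangle|$. The partial step has the same form, with bounded coefficients. Since $|\mu|<1$ and $|q|\le q_0<1$, we conclude that at $S_x(s)$
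\begin{equation}\label{overlap}
|\langle\f v,\f a\rangle|+|\langle\f v,\f b\rangle|+|\langle\f b,\f a\rangle|+|\langle\f b,r\f a\rangle|\prec W^{-1/2}\,.
\end{equation}

In case (B), we propagate orthonormal bases of the ranges of $t_\circ$ and $t_\circ'^*$. They become almost orthonormal bases of the ranges of $\Pi$ and $\Pi'$. As $n$ is fixed and $\tr\Pi r^i=\tr(r\,\Pi'r^{i-1}\Pi)$, all three bounds in \eqref{estP} follow from \eqref{overlap}.

In case (A), we apply \eqref{overlap} to the singular vectors of $t_\circ$ and $t_\circ'$, and use $g_\circ\prec\fg$. This gives
\begin{equation*}
|t^*\f v|^2+|t'\f v|^2\prec\fg/W\,,\qquad\hs{t't}+\hs{t'rt}\prec\fg W^{-1/2}\,,
\end{equation*}
which proves the first two bounds in \eqref{estP}. For the third one, write
\begin{equation*}
\tr\Pi^jr^i=-\tr(B\,t'r^{i-1}t)\,,\qquad B:=(1-R^*R)^{j-1}R^*\,.
\end{equation*}
By Lemma \ref{lem:slow} we have $\hs{B-B_\circ}\prec\fg W^{-1/2}$. So replacing $B$ by $B_\circ$ costs $O_\prec(\fg^2/W)$. The matrix $t_\circ B_\circ t_\circ'$ has trace norm at most $g_\circ$. Applying \eqref{overlap} to its singular vectors gives $\tr(B_\circ t'r^{i-1}t)\prec\fg W^{-1/2}$. Hence $\tr\Pi^jr^i\prec\fg\Psi$, and Proposition \ref{prop:est} is proved.\qed

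\end{document}
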